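\documentclass[aps,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Real}{\operatorname{Re}}

\begin{document}

\title{Corrections to scaling for loop-erased walks in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that erasing the loops of an $N$-step simple random walk on the square
lattice leaves on average $\langle n\rangle=AN^{5/8}+B+O(N^{-3/8+\epsilon})$ steps,
for every $\epsilon>0$. Thus the only correction-to-scaling exponent below 1 that can
occur is $\Delta=5/8$, which replaces the numerical estimate $\Delta=0.6$. The
correction is produced by the two ends of the walk. The proof starts from an exact
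free-fermion formula for the probability that a loop-erased walk between two bulk
points uses the sides of a given face. We express $B$ in terms of the infinite
loop-erased walk, but we do not prove $B\neq0$. Published data suggest $B\approx-0.65$.
\end{abstract}

\maketitle

\section{Introduction}

A loop-erased random walk (LERW) is what remains of a simple random walk when its
cycles are deleted in the order in which they close \cite{Lawler80}. We write $N$ for
the number of steps taken and $n$ for the number that survive. On the square lattice
$\langle n\rangle$ grows as $N^{D/2}$ with $D=5/4$.

This value of $D$ was predicted in \cite{Majumdar} and proved by Kenyon \cite{Kenyon},
in the form
\be
 \langle M_R\rangle=R^{5/4+o(1)},                                  \label{kenyon}
\ee
where $M_R$ is the erased length of a walk stopped at distance $R$. For walks between
two boundary points of a domain, the probability of using a given edge was later found
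up to constants \cite{Lawler14}, and then asymptotically \cite{BLV}, with a relative
error $O(R^{-u})$ for a small unspecified $u>0$. This led to convergence to SLE$_2$ in
the natural parametrization \cite{LV}. None of these results identifies a correction
term.

The corrections at fixed $N$ were measured by Grassberger \cite{Grassberger}, along
with the scaling in three and four dimensions. He described the planar data by
\be
 \langle n\rangle\approx AN^{5/8}\,(1+b_1N^{-\Delta}),\qquad \Delta=0.6,   \label{fit}
\ee
and left the derivation of $\Delta$ as an open problem. We know of no later solution,
although a constant background is sometimes allowed for in fits of LERW lengths
\cite{Xiao}. We shall prove the following.

\medskip\noindent{\bf Theorem.} {\it There are constants $A>0$ and $B$ such that, for
every $\epsilon>0$,}
\be
 \langle n\rangle_N=AN^{5/8}+B+O(N^{-3/8+\epsilon}).               \label{main}
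\ee

The relative error in Eq.~(\ref{main}) is $O(N^{-1+\epsilon})$. In particular there is
no relative correction of order $N^{-1/2}$, the ratio of the lattice spacing to the
size of the walk. Such a term would dominate $B$, and its absence is a cancellation that
has to be checked.

Several of our tools are known. A branch cut ending next to the marked edge was used
in \cite{Kenyon,Lawler14,BLV}, and matrix-valued connections for spanning trees in
\cite{KW}. The fermionic description of LERW is that of the $O(-2)$ model \cite{WF}.
Half-line problems on the square lattice were solved in \cite{slit}, plane-wave
expansions of twist fields are familiar from the Ising model \cite{Palmer}, and our
contour integrals follow \cite{FO}. Continuum three-point constants for loop models
are given in \cite{Ang}. The new ingredient is a particular connection, with parabolic
monodromies at the two ends and at the marked face. It gives the same weight to every
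path through that face, however the path winds.

Below, $c$ and $C$ are positive constants that may change from line to line and may
depend on $\epsilon$. Standard random walk estimates (local limit theorem, Harnack
inequality, half-plane Poisson kernel, Beurling estimate) are taken from \cite{LL}.

\section{Calculations}

\subsection{Decomposition into scales}

We rotate and scale the lattice so that the steps are $(\pm\frac12,\pm\frac12)$, and we
identify faces with their centers. Let $X$ be the walk and $\gamma_N$ the erasure of its
first $N$ steps. For a walk started at $x$, let $W_N(x,f,y)$ be the expectation of
$1\{X_N=y\}$ times the number of sides of the face $f$ used by $\gamma_N$. Put
\[
 \rho=\left(|x-f|^{-2}+|y-f|^{-2}+|x-y|^{-2}\right)^{-1/2},
\]
which is comparable to the smallest of the three distances. Choose a smooth
$\varphi\geq0$, supported in $[1,2]$, with $\int\varphi(r)\,dr/r=1$. Every edge borders
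two faces, so for any fixed $f$ translation invariance gives
\be
 \langle n\rangle_N=\int_0^\infty U(N,r)\,\frac{dr}r,\qquad
 U(N,r)=\frac12\sum_{x\neq y}\varphi(\rho/r)\,W_N(x,f,y).           \label{U}
\ee
We need one estimate for large $r$ and one for small $r$. Let $\mathcal V_M$ be the span
of the constant function and of the functions $r^{-i}\ln^jr$ with $2\leq i\leq M$ and
$0\leq j\leq i$. Note that $i=1$ is missing.

\medskip\noindent{\bf Proposition 1.} {\it For every small $\epsilon>0$ there is an $M$
with the following property. Let $H$ be large and $L=\ln H$. For
$H^{\epsilon-1/2}\leq\zeta\leq L$ there are functions $\Pi_\zeta\in\mathcal V_M$,
measurable in $\zeta$ and depending on $H$, such that}
\[
 U(N,r)=r^{5/4}\,\Pi_\zeta(r)+O(H^{-1})\qquad
 \text{whenever }N\leq H\text{ and }r=\zeta\sqrt N\geq H^\epsilon .
\]

\noindent{\bf Proposition 2.} {\it For a walk started at $0$, the mean number of sides
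of $f$ used by $\gamma_N$ has a limit $\pi(f)$ as $N\to\infty$. With
$U_\infty(r)=\sum_f\varphi(|f|/r)\pi(f)$, we have for all $N$ and $r$}
\[
 |U(N,r)-U_\infty(r)|\leq Cr^4N^{-3/8+\epsilon}.
\]

Proposition 1 says nothing about the size of the coefficients of $\Pi_\zeta$. They
will be bounded in Sec.~\ref{results} by comparison with Proposition 2. For this reason
rather crude estimates suffice in its proof, which occupies the next four subsections.

\subsection{An exact formula}

Let $\cL$ be $\lambda$ minus the adjacency matrix, and let $G=\cL^{-1}$. We shall write
\[
 \lambda=4\cosh(\kappa/2)=4+m^2/2,\qquad
 W(\lambda)=\sum_N4^N\lambda^{-N-1}W_N(x,f,y).
\]
Give an $N$-step walk the weight $\lambda^{-N-1}$. The walks with a prescribed erasure
$\gamma$ then have total weight $\det G|_\gamma$, the determinant of $G$ restricted to
the sites of $\gamma$ (\cite{LL}, Chap.~9). For the moment we work in a large box with
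absorbing boundary, and with $|\lambda|$ large.

Draw well separated rays from $x$, $f$ and $y$, parallel to the coordinate axes and
with three different directions. Each ray passes through a row of sites. We call an
edge {\it cut} if it joins one of these sites to one of its two neighbors on the right
of the ray. The cut edges of a ray are those crossed by a dual path, which starts in
$f$ or in the face just behind $x$ or $y$. We place punctures in these three faces.

Let $[\xi,\xi']=\det(\xi,\xi')$ for $\xi,\xi'\in\mathbb C^2$, and set
\[
 \xi_1=(1,0),\quad \xi_2=(0,1),\quad \xi_3=(-1,-1),\qquad
 T_i\xi=\xi+2[\xi_i,\xi]\,\xi_i .
\]
Direct multiplication gives $T_1T_2T_3=-1$. Assign the indices $3,2,1$ to the rays in
the order in which a large oriented circle meets them. A cut edge of ray $i$, traversed
in the sense of this circle, carries the parallel transport $T_i$, with an additional
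factor $-1$ on the ray of $f$. All other edges carry the identity. The monodromy at
infinity is trivial, so this is a flat connection on the sphere with three punctures.

Put Grassmann variables $\psi_1,\psi_2$ on each site, and let $\psi_\xi$ be their linear
combination with coefficient vector $\xi$. The weight $\exp(-\psi_2\cL\psi_1)$ defines a
normalized average with
$\langle\psi_\xi(u)\psi_{\xi'}(v)\rangle_0=[\xi,\xi']G(u,v)$. To include a transport $T$
from $u$ to $v$, we replace $\psi_\xi(v)$ by $\psi_{T\xi}(v)$ in the term of the edge
$uv$. Near ray $i$, write $\phi=\psi_{\xi_i}$ and $\bar\phi=\psi_{\xi'}$, where
$[\xi_i,\xi']=1$. Consider
\begin{align}
 \cO_x&=\phi(x)\exp\Big(\pm2\sum_{\rm cut}\phi(u)\phi(v)\Big),
        \qquad\text{and likewise }\cO_y,\nonumber\\
 \cO_f&=e^{-\bar\phi V\phi}\,\mathcal P(\phi),\qquad
 \mathcal P(\phi)=\Big(\sum_{ww'}\pm\,\phi(w)\phi(w')\Big)
        \exp\Big(\pm2\sum_{\rm cut}\phi(u)\phi(v)\Big).             \label{ops}
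\end{align}
Here $u$ is the end of the cut edge that lies on the ray. The symmetric matrix $V$
equals 2 on the cut edges of the ray of $f$, and 0 elsewhere. The exponentials are
exactly the factors by which the connection changes the weight. Their signs are fixed
by the orientation and will play no role. The sum over $ww'$ runs counterclockwise over
the four sides of $f$, with a minus sign for the side that is cut.

\medskip\noindent{\bf Lemma 1.} {\it $W(\lambda)=\pm\langle\cO_x\cO_f\cO_y\rangle_0$,
with a sign that depends only on the directions and labels of the rays.}

\medskip\noindent{\it Proof.} Fix a side $ww'$ and expand the edge factors. Every site
must receive exactly two variables. The insertions at $x,w,w',y$ are therefore joined in
pairs by two disjoint self-avoiding paths, and the other sites contribute the Grassmann
integral restricted to them. A path from $\psi_\xi$ to $\psi_{\xi'}$ with total transport
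$T$ contributes $[T\xi,\xi']$, as one sees by gauging $T$ away along it.

Suppose that $w$ is joined to $w'$. Unless the path is the side $ww'$ itself, it forms a
cycle with that side, and $x$ and $y$ lie in the same component of its complement. The
other component contains no puncture, except perhaps $f$. Hence the vector inserted at
$w$ is transported to a multiple of the one inserted at $w'$, and the contribution is
zero.

Otherwise the two paths and the side form a self-avoiding path $\gamma$ from $x$ to $y$.
A cycle disjoint from $\gamma$ has all three punctures on one side. The connection can
thus be gauged away on the remaining sites, which contribute $\det G|_\gamma$ after
normalization.

To find the remaining factor, deform $\gamma$ into a simple arc through the three
punctures. Transport the vectors of $x$ and $y$ along the arc to $f$. Bracket each with
the vector of $f$, continuing the latter counterclockwise from the incoming to the
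outgoing half of the arc. Let $\iota(\gamma)$ be the product of the two brackets. If
$\gamma$ runs from $w$ to $w'$, this is its contribution. If it runs from $w'$ to $w$,
the continuation in Eq.~(\ref{ops}) is clockwise, which changes the sign. But the
pairing of the four insertions is then odd, so the contribution is again $\iota(\gamma)$.

The number $\iota(\gamma)$ is unchanged by isotopies that fix the punctures. Indeed, the
vectors of $x$ and $y$ are fixed by their local monodromies, while that of $f$ only
changes sign and occurs twice. Any two simple arcs through three given points of the
sphere, in a given order, are isotopic, because the pure mapping class group of the
thrice-punctured sphere is trivial. So we may evaluate $\iota$ on an arc that crosses no
cut. This gives $\pm1$, since $[\xi_i,\xi_j]=\pm1$ for $i\neq j$. \hfill$\Box$

\subsection{Separating the three rays}

We first choose the rays. After a lattice symmetry, the horizontal extent of the three
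points is at least their vertical extent. Relabel them so that $x_1$ is leftmost and
$x_2$ is rightmost. After further reflections, $x_3$ is horizontally at least as close
to $x_1$ as to $x_2$, and is not lower than $x_1$. Let the rays have directions
$\mathbf d_1$ (left), $\mathbf d_2$ (right) and $\mathbf d_3$ (up). Take unit vectors
$\mathbf n_{12},\mathbf n_{13},\mathbf n_{32}$ with polar angles
$0^\circ,45^\circ,-13^\circ$. Then $x_j-x_i$, $\mathbf d_j$ and $-\mathbf d_i$ all lie
within $77^\circ$ of $\mathbf n_{ij}$.

A finite smooth partition of unity, depending only on the directions of the three
vectors $x_j-x_i$, now lets us keep all these choices fixed, with $80^\circ$ in place of
$77^\circ$. Suppose that $\rho$ is large, and that $u$ and $v$ are on or next to rays
$i$ and $j$. Then $v-u$ lies within $85^\circ$ of $\mathbf n_{ij}$, and
\be
 |v-u|\geq c\,\big(|x_j-x_i|+|u-x_i|+|v-x_j|\big).                  \label{sep}
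\ee

Next we carry out the contractions inside each operator. For an external Grassmann
field $\chi$, put $\cF_i(\chi)=\langle\cO_i(\psi+\chi)\rangle_0$. Since
$\langle\phi\phi\rangle_0=0$, we have $\cF_x=\cO_x$ and $\cF_y=\cO_y$. At $f$, let
$\chi,\bar\chi$ denote the components corresponding to $\phi,\bar\phi$, and shift the
integration variables by them. The integral over $\bar\phi$ imposes
$(\cL+V)\phi=\cL\chi$, and so
\be
 \cF_f=Z\,\mathcal P(\Psi)\,e^{-\bar\chi V\Psi},\qquad
 \Psi=\chi-(\cL+V)^{-1}V\chi,\qquad Z=\frac{\det(\cL+V)}{\det\cL}.   \label{Ff}
\ee
Note that $\cL+V$ is $\lambda$ minus a signed adjacency matrix. Its inverse has norm at
most $1/{\rm dist}(\lambda,[-4,4])$.

It remains to contract different rays with each other. Suppose that between each pair
of rays we have a Hilbert--Schmidt (HS) factorization
$G(u,v)=\sum_kE_k(u)E'_k(v)$, where the sum may also be an integral. Substitute
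$\chi=\sum_kE_k\vartheta_k$ in $\cF_i$, with two-component Grassmann generators
$\vartheta_k$, and with the sum running over both pairs that contain $i$. This gives a
vector $\mathbf F_i$ in the Fock space in which the monomials are orthonormal. By Wick's
theorem, the full average is a sum over three sets of generators,
\be
 \langle\cO_x\cO_f\cO_y\rangle_0=
 \sum_{I,J,K}\pm\,\mathbf F_x(I,J)\,\mathbf F_f(J,K)\,\mathbf F_y(K,I),\qquad
 |\langle\cO_x\cO_f\cO_y\rangle_0|\leq\prod_i\|\mathbf F_i\|,       \label{wick}
\ee
where the bound is the Cauchy--Schwarz inequality.

Each $\mathbf F_i$ is a finite sum of terms, each consisting of one or two linear forms
times a Gaussian $\exp(\frac12\vartheta\mathsf M\vartheta)$. Multiplication by a linear
form is bounded by the norm of the form. Bringing the antisymmetric matrix $\mathsf M$
to normal form shows that the Gaussian has norm $e^{\Xi(\mathsf M)/4}$, where
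$\Xi(\mathsf M)=\ln\det(1+\mathsf M^*\mathsf M)$. We shall use
\be
 \Xi(\mathsf M)\leq\|\mathsf M\|_{\rm HS}^2,\qquad
 \Xi(\mathsf M+\mathsf M')\leq2\,\Xi(\mathsf M)+2\,\Xi(\mathsf M').  \label{Xi}
\ee
Also, multiplying $\mathsf M$ by bounded operators increases $\Xi$ by at most a constant
factor. In particular, Eq.~(\ref{wick}) is an entire function of the linear forms and of
the HS matrices $\mathsf M$.

For large $|\lambda|$ all these objects have convergent walk expansions, with
exponentially decaying matrix elements, and we can send the box to infinity. For any
$\lambda\notin[-4,4]$, $G$ decays exponentially. By Eq.~(\ref{sep}) it is then absolutely
summable between two rays, so it can be factorized with one index $k$ for each pair
$(u,v)$. Together with the formula for $Z$ below, Eq.~(\ref{wick}) therefore continues
$W(\lambda)$ analytically to $\mathbb C\setminus[-4,4]$.

\subsection{Plane waves}

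We now evaluate the $\cF_i$ on plane waves. Turn the ray of $f$ into the positive first
axis, with $f=0$. Let $u_j=(j+\frac12,0)$ for $j\in\mathbb Z$, and let $Y_j^\pm$ denote the
sum of a function over the two upper or lower neighbors of $u_j$. The wave
$E(u)=e^{-\alpha u_1+\beta u_2}$ solves $\cL E=0$ if
$\cosh\frac\alpha2\cosh\frac\beta2=\cosh\frac\kappa2$. We assume $\Real\alpha>0$ and
$\Real\kappa>0$. With $E_j=E(u_j)$ and $\nu=2\cosh\frac\alpha2\sinh\frac\beta2$, we have
$Y_j^\pm E=(\frac\lambda2\pm\nu)E_j$.

For an $\ell^2$ solution in a half-plane with boundary values $D$, Fourier transformation
gives $\frac\lambda2D-Y^\pm=\sigma D$. Here $\sigma$ is the convolution with symbol
\[
 \sqrt{2\cosh\kappa-2\cos\theta}=\tau(i\theta)\,\tau(-i\theta),\qquad
 \tau(P)=e^{\kappa/4}\,(1-e^{-\kappa-P})^{1/2}.
\]

This also determines $Z$. Take first a cut along a finite interval $\mathcal I$ of the
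axis. Integrating out the half-planes leaves $2\sigma$ on the axis, and the cut deletes
its matrix elements between $\mathcal I$ and the complement. By Jacobi's identity the
ratio of determinants is $\det\sigma|_{\mathcal I}\,\det\sigma^{-1}|_{\mathcal I}$. As
$\mathcal I$ grows, the loop expansion shows that this ratio tends to $Z^2$, with one
factor $Z$ for each end. The strong Szeg\H o theorem \cite{BS} gives the limit
$\exp(2\sum_{j\geq1}j\,|c_j|^2)$ for real $\kappa$, where $c_j=-e^{-j\kappa}/2j$ are the
Fourier coefficients of the logarithm of the symbol. Hence
\be
 Z=(1-e^{-2\kappa})^{-1/4}=e^{\kappa/4}\,(2\sinh\kappa)^{-1/4}.      \label{Z}
\ee

Let $\Psi$ be as in Eq.~(\ref{Ff}), with $\chi=E$. Thus $(\cL+V)\Psi=0$ and
$\Psi-E\in\ell^2$. For $j\geq0$ put $d_j=\Psi(u_j)$ and
$y_j=\frac\lambda2d_j-Y_j^+\Psi$, and extend both sequences by zero to $j<0$. The
equation at $u_j$ gives $Y_j^\pm\Psi=\pm\frac\lambda2d_j-y_j$ for $j\geq0$.

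Apply the half-plane relation to $\Psi-E$. On the ray, its boundary values are $d_j-E_j$
from above and $-d_j-E_j$ from below. Taking the difference and the sum, we get
\[
 (\sigma d)_j=\nu E_j,\quad(\sigma^{-1}y)_j=-E_j\quad(j\geq0),\qquad
 \Psi(u_j)=E_j+(\sigma^{-1}y)_j\quad(j<0).
\]
These Wiener--Hopf equations have the unique solutions
\be
 \sum_jd_je^{-P(j+1/2)}=\frac{\nu}{2\,\tau(\alpha)\tau(P)\sinh\frac{\alpha+P}2},\qquad
 \sum_jy_je^{-P(j+1/2)}=-\frac{\tau(\alpha)\tau(P)}{2\sinh\frac{\alpha+P}2}. \label{WH}
\ee
To check this, note that $\tau(-P)^{\pm1}$ is a series of left shifts. It acts on
$(E_j)_{j\geq0}$ as multiplication by $\tau(\alpha)^{\pm1}$.

Define
\[
 g_+=g_+(\alpha)=e^{\alpha/4}\tau(\alpha)=\Big(2\sinh\frac{\kappa+\alpha}2\Big)^{1/2},
 \qquad g_-=\nu/g_+ .
\]
The corners of $f$ are $u_0$, $u_{-1}$ and $w_\pm=(0,\pm\frac12)$. Since
$\Psi(w_\pm)=\sum_{j\geq0}(-1)^jY_j^\pm\Psi$, Eq.~(\ref{WH}) gives
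\[
 \Psi(u_0)=e^{-(\kappa+\alpha)/4}g_-,\qquad
 \Psi(u_{-1})=e^{-(\kappa-\alpha)/4}g_+,\qquad
 \Psi(w_\pm)=\sqrt{\frac\lambda2}\;
 \frac{e^{-\alpha/4}g_+\pm e^{\alpha/4}g_-}{2\cosh(\alpha/2)} .
\]
The sum over the sides of $f$ in $\mathcal P$ is
$\phi(u_0)[\phi(w_+)+\phi(w_-)]+[\phi(w_+)-\phi(w_-)]\phi(u_{-1})$. We describe a
bilinear expression by its kernel, i.e.\ its value on two waves $E$ and $E'$. Including
the factor $Z$, the kernel of the sum over sides is
\be
 \frac{\sqrt{\lambda/2}}{(2\sinh\kappa)^{1/4}}\;g_-g_+'
 \left[\frac{e^{-(\alpha+\alpha')/4}}{\cosh(\alpha'/2)}
      +\frac{e^{(\alpha+\alpha')/4}}{\cosh(\alpha/2)}\right].       \label{ins}
\ee
The kernel of $-\bar\chi V\Psi$ is $2\sum_{j\geq0}E'_j(y_j+\nu'd_j)$, which equals
\be
 S=\frac{g_-g_-'-g_+g_+'}{2\sinh\frac{\alpha+\alpha'}4}
  +\frac{g_-g_-'+g_+g_+'}{2\cosh\frac{\alpha+\alpha'}4}.            \label{S}
\ee
The cut sum in $\mathcal P$ has kernel $\sum_jd_jY_j^-\Psi'$. Its symmetric part does not
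contribute, and Parseval's formula reduces it to $-\sum_jd_jy_j'=g_-g_+'I$, with
\be
 I=\int_{-\pi}^{\pi}\frac{d\theta}{2\pi}\,\frac{g_+(-i\theta)}{g_+(i\theta)}\,
 \frac{e^{(\alpha+i\theta)/4}}{2\sinh\frac{\alpha+i\theta}2}\,
 \frac{e^{-(\alpha'-i\theta)/4}}{2\sinh\frac{\alpha'-i\theta}2}.    \label{I}
\ee

At an end $x$ we normalize the waves to 1 at $x$. Because of the factor $\phi(x)$, the
first site of the ray may be given weight $\frac12$ in the cut sum. Again up to a
symmetric part, the kernel of that sum is then
\be
 F=-\frac{\nu'}2\coth\frac{\alpha+\alpha'}2 .                       \label{F}
\ee

Finally, we expand $G$ in plane waves. For small $q\in\mathbb C^2$ define $p(q)$ by
$q_1\pm q_2=4\sinh\frac{p_1\pm p_2}4$. Then $e^{-p\cdot u}$ solves the free equation when
$q\cdot q=m^2$. For a unit vector $\mathbf n$ and real $s$, take
$q=\omega\mathbf n+is\mathbf n^\perp$ with $\omega=\sqrt{m^2+s^2}$. Suppose that
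$|\arg m^2|\leq3\pi/4$, that $|m|\leq K$ with $K$ small, and that $K|u|\geq1$. For $u$
within $85^\circ$ of $\mathbf n$ we have $\Real(p\cdot u)\geq c(|m|+|s|)|u|$ when
$|s|\leq K$, and
\be
 G(0,u)=\int_{-K}^K\frac{e^{-p\cdot u}\,ds}
 {4\pi\omega\cosh\frac{p_1+p_2}4\cosh\frac{p_1-p_2}4}+O(e^{-cK|u|}).   \label{G}
\ee
If $\mathbf n$ is the edge direction closest to $u$, this is the Fourier integral for $G$
with one integration done by residues and the other truncated. For other $\mathbf n$ we
rotate the contour on the curve $q\cdot q=m^2$. This is allowed because $ds/\omega$ is
the restriction of a holomorphic form that does not depend on $\mathbf n$. The arcs swept
out by the endpoints contribute $O(e^{-cK|u|})$.

\subsection{Expansion in the lattice spacing}

We now prove Proposition 1. Call a quantity {\it negligible} if it is $O(H^{-k})$ for
every $k$. Set $K=L^3/r$ and $a=1/r$, and denote rescaled variables by hats:
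$\hat m=m/a$, $\hat s=s/a$, $\hat q=q/a$, $\hat x=ax$.

{\it Contour.} We have $W_N=(2\pi i)^{-1}\oint(\lambda/4)^NW(\lambda)\,d\lambda$. The
right half of our contour consists of the arc $|m^2|=1/N$, $|\arg m^2|\leq3\pi/4$, and of
the straight segments from its ends to $\lambda=\pm4i$. On it,
$|\lambda/4|^N\leq Ce^{-cN|m|^2}$ and ${\rm dist}(\lambda,[-4,4])\geq c|m|^2$. The left half is
its mirror image. Since the lattice is bipartite, the left half contributes $(-1)^N$
times the parity of $x-y$ times the right half.

Between two rays we replace $G$ by the integral in Eq.~(\ref{G}) if $|m|\leq K$. If
$|m|>K$ we replace it by zero, using $|G(0,u)|\leq C|m|^{-2}e^{-c|m||u|}$. By
Eq.~(\ref{sep}), the remainder has negligible $\ell^1$ norm in both cases. We shall
restore it below.

For the plane waves we use the measure $dt=|ds|/(|m|+|s|)$, where $t=\ln(1+|s|/|m|)$
ranges over an interval of length $O(L)$. The rest of the integrand of Eq.~(\ref{G})
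becomes a bounded multiplier. It includes the factor $e^{-p\cdot(x_j-x_i)}$, which carries
all the dependence on the positions. On each ray $\Real\alpha$, $|\alpha|$ and $|q|$ are
comparable to $|m|e^t$, and $|\nu|\leq C|q|$.

{\it Analyticity.} Keep the hatted variables fixed, so that $|\hat q|\leq CL^3$. The
quantities $\kappa/a$, $p/a$, $\nu/a$ and $g_\pm/\sqrt a$ are even holomorphic functions of
$a$ for $|a|\leq L^{-5}$. Hence the multipliers and $F$ are even and holomorphic. The
kernel $S$ is holomorphic, and so is $a^{-3/4}$ times the kernel (\ref{ins}).

The integral (\ref{I}) needs more care, and we split it at $|\theta|=aL^4$. After the
substitution $\theta=a\hat\theta$, the inner part of $aI$ is holomorphic. It is bounded by
\be
 C\int\frac{d\hat\theta}{(|\hat q|+|\hat\theta|)(|\hat q'|+|\hat\theta|)}
 \leq C\,\frac{1+|t-t'|}{|\hat q|+|\hat q'|}.                       \label{Ibound}
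\ee
For each sign of $\theta$, the outer integrand is $\theta^{-2}$ times a function of
$(a/\theta,\theta)$ that is holomorphic and bounded for $|a/\theta|\leq2L^{-4}$ and
$|\theta|\leq4$. We can therefore integrate its double power series term by term. The
term $a^k\theta^{l-k-2}$ gives two nonnegative powers of $a$ in $aI$, except for $l=k+1$,
when it gives $a^{k+1}\ln(\pi/aL^4)$. The resulting series converge for $|a|\leq L^{-5}$.

Thus $aI$ is a holomorphic function of $a$ and $b=a\ln a$, regarded as independent
variables. The kernels $F$, $S$ and $g_-g_+'I$ are bounded by a power of $L$ for
$|a|,|b|\leq L^{-5}$. On a smaller polydisc $|a|,|b|\leq L^{-C_0}$, Cauchy's estimate shows
that they differ from their values at the origin by $O(1)$ in HS norm.

{\it Bounds.} At $a=b=0$, the kernels $S$ and $g_-g_+'I$ are $O((1+|t-t'|)e^{-|t-t'|/2})$. For
the second one, Eq.~(\ref{Ibound}) now applies to the whole integral. Their squared HS
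norms are thus $O(L)$. The kernel $F$ becomes
\[
 -\frac{\nu'}{\alpha+\alpha'}=-\frac{\nu'}{\alpha'}\,1\{t'>t\}+O(e^{-|t-t'|}).
\]
The integration operator on an interval of length $O(L)$ has singular values $O(L/j)$,
and $\sum_j\ln(1+CL^2/j^2)=O(L)$. By Eq.~(\ref{Xi}), all three Gaussians have $\Xi=O(L)$
throughout the polydisc. The linear forms and prefactors are $O(H^C)$. Hence
Eq.~(\ref{wick}) is $O(H^C)$, and this remains true after any perturbation of size $O(1)$
of the linear forms and, in HS norm, of the Gaussians.

We now restore the remainder of $G$, using one extra index $k$ for each of its entries.
This is a negligible perturbation, because the forms in Eqs.~(\ref{ops}) and (\ref{Ff})
and the plane-wave factors have operator norms $O(H^C)$. By Cauchy's estimate it changes
$W(\lambda)$ negligibly. In particular $W(\lambda)=O(H^C)$ on the whole contour, so the part
$|m|^2>L^2/N$ can be dropped. On the rest of the contour $|m|\leq K$, and up to negligible
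errors
\be
 W(\lambda)=a^{3/4}\,\Phi(a,b;\hat m,\hat x-\hat f,\hat y-\hat f).      \label{Phi}
\ee
Here $\Phi$ is holomorphic and $O(H^C)$ on the polydisc. The same holds if $\hat x$ and
$\hat y$ are given complex displacements of size $L^{-3}$, since the multipliers stay
bounded.

{\it The first order vanishes.} We claim that $\partial_a\Phi=\partial_b\Phi=0$ at $a=b=0$.
The multipliers and the two end operators are even in $a$ and independent of $b$, so only
$\cF_f$ has to be examined.

The square bracket in Eq.~(\ref{ins}) is $2+O(a^2)$. Up to relative order $a^2$, the
insertion is therefore a multiple of the product of the two Grassmann linear forms
$g_-(\chi)$ and $g_+(\chi)$. It annihilates every term in the exponent that contains one
of these forms as a factor. The first term of Eq.~(\ref{S}) is even in $a$. The second is
$\frac12(g_-g_-'+g_+g_+')+O(a^3)$, and is annihilated at first order.

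For $I$, regard $\kappa,\alpha,\alpha'$ as $a$ times independent variables in the right
half-plane. This neglects only relative corrections of order $a^2$. We have
\[
 \frac d{dP}\,\frac{e^{\pm P/4}}{2\sinh(P/2)}=-\frac{1+O(P^2)}{P^2},\qquad
 \frac{g_+(-i\theta)}{g_+(i\theta)}=
 \Big(\frac{\kappa-i\theta}{\kappa+i\theta}\Big)^{1/2}\big[1+O(a^2+\theta^2)\big].
\]
It follows that $\partial_{\hat\alpha}\partial_{\hat\alpha'}(aI)$ is independent of $a$, up to
an error $O\big(a^3\int d\theta/(a^2+\theta^2)\big)=O(a^2)$. So the coefficients of $a$ and of
$b$ in $aI$ are each a function of $\hat\alpha$ plus a function of $\hat\alpha'$. After
multiplication by $g_-g_+'$, every such term has a factor $g_+(\chi)$ or $g_-(\chi)$, and is
annihilated. This proves the claim.

{\it Summation.} Insert Eq.~(\ref{Phi}) into Eq.~(\ref{U}). We may cut the sum off smoothly
at $|x-f|,|y-f|\approx L\sqrt N$, since the walk gets that far with negligible
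probability. The summand, including the partition of unity, is then smooth and compactly
supported, with $j$-th derivatives $O(H^C(L^3/r)^j)$. Since $r\geq H^\epsilon$, Poisson
summation replaces the sum by $4a^{-4}\int d\hat x\,d\hat y$ with a negligible error. It also
shows that the alternating sum from the left half of the contour is negligible.

Furthermore $d\lambda=a^2\,d\hat m^2/2$, and
$(\lambda/4)^N=(1+a^2\hat m^2/8)^{1/(a\zeta)^2}$ is even, holomorphic and bounded on the
polydisc. In hatted variables, all contours and cutoffs depend only on $\zeta$ and $H$.
Hence, up to a negligible error, $U(N,r)$ is $a^{3/4-4+2}=r^{5/4}$ times a function of
$(a,b)$ that depends only on $\zeta$ and $H$. This function is holomorphic and $O(H^C)$ on
the polydisc, and has no linear terms. Since $a\leq H^{-\epsilon}$, truncating its Taylor
series at a sufficiently high degree $M=M(\epsilon)$ costs $O(H^{-1})$ in $U$. This proves
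Proposition 1. \hfill$\Box$

\subsection{The ends of the walk}

To prove Proposition 2 we return to the usual coordinates on $\mathbb Z^2$, which changes
$r$ only by a constant factor. Let $\cQ_R=[-R,R]^2$.

{\it Initial segments.} Let $\eta$ be a self-avoiding path from 0, stopped at its first
point $v\in\partial\cQ_R$. We claim that there is a number $\pi(\eta)$ such that, for large
$N$ and $R\leq N^{2/5}$,
\be
 \PP(\gamma_N\text{ begins with }\eta)=
 \pi(\eta)\left[1+O\Big(\Big(\frac{R^2}N+\frac{R^5}{N^2}\Big)\ln^2N\Big)\right]. \label{init}
\ee
Put $\mu=\lambda-4$ and $G_\eta=G|_\eta$. A contributing walk consists of a walk with
erasure $\eta$, followed by a walk from $v$ that never returns to $\eta$. By a last-exit
decomposition, walks of the second kind have weight $(G_\eta^{-1}\mathbf 1)_v/\mu$. The
generating function of the left side of Eq.~(\ref{init}) is therefore
$(\adj G_\eta\,\mathbf 1)_v/\mu$, where $\adj$ denotes the adjugate. We integrate it along
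the same contour as before.

Let $\varepsilon_\theta=4-2\cos\theta_1-2\cos\theta_2$, and let $\int$ denote the average over
the Brillouin zone. Give the charge distributions $\varrho$ on $\eta$ with zero total charge
the norm $\|\varrho\|^2=\int|\hat\varrho|^2/\varepsilon_\theta$. Complete an orthonormal basis of
this space by the harmonic measure $h$ of $\eta$ from infinity, whose massless potential is
constant on $\eta$. In this basis, $G_\eta$ has blocks $1+\cK$, $\mathbf b$, $\mathbf b^T$ and
$g$, where
\[
 \cK(\varrho,\varrho')=-\mu\int
 \frac{\hat\varrho(\theta)\hat\varrho'(-\theta)}{\varepsilon_\theta(\mu+\varepsilon_\theta)},\qquad
 \mathbf b(\varrho)=-\mu\int\frac{(\varrho,c_\theta)}{\varepsilon_\theta(\mu+\varepsilon_\theta)},\qquad
 c_\theta(u)=\sum_wh(w)\cos\big(\theta\cdot(u-w)\big)-1 .
\]
We may multiply $e^{i\theta\cdot u}-1$ and $c_\theta(u)$ by a smooth cutoff that equals 1 on
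$\cQ_R$ and vanishes outside $\cQ_{2R}$. Their Dirichlet norms are then
$O(R\sqrt{\varepsilon_\theta})$ and $O(R^2\varepsilon_\theta)$, and the second function has
Laplacian $O(\varepsilon_\theta)$. On the right half of the contour, the trace norm of $\cK$ and
the norm of $\mathbf b$ are thus $O(\varsigma)$, with $\varsigma=R^2|\mu|\ln N$. Also
$g=O(\ln N)$.

Let $\mathbf k$ be the functional $\varrho\mapsto\varrho(v)$, which has norm at most 2. With a
factor $J_\eta>0$ from the change of basis,
\be
 (\adj G_\eta\,\mathbf 1)_v=
 J_\eta\big[h(v)\det(1+\cK)-\mathbf k^T\adj(1+\cK)\,\mathbf b\big].   \label{adj}
\ee
Let $\mathcal H(u)$ be the probability that a walk from $u$ first hits $\eta$ at $v$. We need
\be
 h(v)\geq c/R,\qquad\sum_{u\in\cQ_{2R}}\mathcal H(u)\leq CR^2h(v).      \label{hm}
\ee
Extend the side of $\cQ_R$ containing $v$ to a line. By the maximum principle, $\mathcal H$ at
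an inner point is at most $\mathcal H$ at its mirror image in this line. On the outer
half-plane, $\mathcal H$ is the Poisson integral of its boundary values. Let $u_*$ be the
point of that half-plane at distance $4R$ straight out from $v$. The Poisson kernel
estimates give $\mathcal H(u_*)\geq c/R$, and they bound the sum in Eq.~(\ref{hm}) by
$CR^2\mathcal H(u_*)$. By Harnack's inequality $\mathcal H(u_*)$ is comparable to
$\mathcal H(\infty)=h(v)$, which proves Eq.~(\ref{hm}).

The charge representing $\mathbf k$ is $\cL_0\mathcal H$, where $\cL_0$ is $\cL$ at $\lambda=4$.
Summation by parts and Eq.~(\ref{hm}) give
$|(\cL_0\mathcal H,c_\theta)|\leq C\varepsilon_\theta R^2h(v)$, and so
$|\mathbf k^T\mathbf b|\leq C\varsigma h(v)$. The square bracket in Eq.~(\ref{adj}) is therefore
$h(v)[1+O((\varsigma+R\varsigma^2)e^{C\varsigma})]$.

The left half of the contour is mapped to the right half by $\lambda\to-\lambda$. This
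replaces $\mathbf 1$ by the alternating function, whose norm as a functional is $O(R)$.
Since the denominator $\mu$ is now bounded away from zero, the generating function is
$O(J_\eta Re^{C\varsigma}\ln N)$, which is $O(J_\eta h(v)R^2e^{C\varsigma}\ln N)$. On both halves,
$e^{C\varsigma}$ is absorbed by the decay of $|\lambda/4|^N$. Integration now gives
Eq.~(\ref{init}), with $\pi(\eta)=J_\eta h(v)$.

{\it Returns.} Let $e$ be an edge in $\cQ_r$, with $r\geq1$, and let $8r\leq R\leq N^{2/5}$. Let
$\mathcal R_R$ be the event that $\gamma_N$ uses $e$ after first reaching $\partial\cQ_R$. Then
\be
 \PP(\mathcal R_R,\,X_N\notin\cQ_{2R})\leq C\,\frac rR\ln N,\qquad
 \PP(\mathcal R_R,\,X_N\in\cQ_{2R})\leq C\Big(\frac rR\Big)^{1/2}\frac{R^2}N\ln^3N. \label{ret}
\ee
To see this, consider the successive times at which $X$ enters $\cQ_{R/2}$ after a visit to
$\partial\cQ_R$. After each of them, $X$ stays inside $\cQ_R$ for $R^2$ steps with probability at
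least $c$. By the local limit theorem, the $k$-th time block of length $R^2$ therefore
contains on average at most $C/k$ such times.

On $\mathcal R_R$, one of these times has the following property. The current erasure already
has its final initial segment $\eta$ up to $\partial\cQ_R$, and the walk goes on to hit $e$
before it hits $\eta$ or $\partial\cQ_R$. By the Beurling estimate and the symmetry of the Green
function, this has conditional probability at most $C(r/R)^{1/2}$. If $X_N\notin\cQ_{2R}$, the
walk must afterwards get from $e$ to $\partial\cQ_R$ without hitting $\eta$, which costs the same
factor again. This gives the first bound.

For the second bound, the passage to $e$ takes at most $R^2\ln^2N$ steps, except with
probability smaller than any power of $N$. If it starts in block $k$, the chance of ending
in $\cQ_{2R}$ is then at most $C\ln^2N/(N/R^2-k+2)$. Summing over $k$ gives the claim.

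Now let $R$ run over the powers of 2 from $R_0\in[8r,16r)$ to $R_1\in(\frac12N^{2/5},N^{2/5}]$.
Let $\mathcal E_R$ be the event that $\gamma_N$ reaches $\partial\cQ_R$, and that $R$ is the first of
these radii whose initial segment contains $e$. Let $\pi(\mathcal E_R)$ be the corresponding sum
of the $\pi(\eta)$. Equations (\ref{init}) and (\ref{ret}) at time $R^4$ give
$\pi(\mathcal E_R)\leq C(r/R)\ln R$.

If $e\in\gamma_N$ but none of the $\mathcal E_R$ occurs, there are three possibilities. Either
$X_N\in\cQ_{R_0}$, or $\mathcal R_{R_1}$ occurs, or $\mathcal R_R\cap\{X_N\in\cQ_{2R}\}$ occurs for some
$R<R_1$. We bound these by the local limit theorem and Eq.~(\ref{ret}), and apply
Eq.~(\ref{init}) to each $\mathcal E_R$. With the sum now extended over all dyadic $R\geq R_0$,
\be
 \PP(e\in\gamma_N)=\sum_R\pi(\mathcal E_R)+O(r^2N^{-2/5}\ln^3N).        \label{edge}
\ee
This is trivially true also when $R_0>R_1$. The same estimate holds at the other end of the
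walk, because $\det G|_\gamma$ is invariant under reversal of $\gamma$.

{\it Walks whose ends are close.} We use the following result of Barlow and Masson
(\cite{BM}, Theorem 1.1). Let $\mathcal D\ni0$ be simply connected, with every point within
distance $R$ of its complement. Then the LERW from 0 to $\partial\mathcal D$ is longer than
$z\langle M_R\rangle$ with probability at most $2e^{-cz}$.

Take for $\mathcal D$ the square of radius $\sqrt N\ln N$. The walk leaves it by time $N$ with
probability smaller than any power of $N$. The probability that it stays inside, ends at
$y$, and has $n>N^{5/8+\epsilon}$ can be bounded by summing over all walk lengths. By Wilson's
algorithm, the result is at most $C\ln N$ times the probability that the path from 0 to $y$ in
the wired spanning tree of $\mathcal D$ is that long. This path is contained in the union of
the branches from 0 and $y$ to the boundary. By the quoted result and Eq.~(\ref{kenyon}),
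$\PP(n>N^{5/8+\epsilon})$ is thus smaller than any power of $N$. Hence
\be
 \big\langle n\,1\{|X_N|\leq20r\}\big\rangle\leq Cr^2N^{-3/8+\epsilon}.   \label{close}
\ee

Finally, write $U(N,r)$ as an average over walks from 0, with a sum over $f$. If $|X_N|>20r$,
then $\varphi(\rho/r)$ differs from $\varphi(|f|/r)+\varphi(|f-X_N|/r)$ by $O(r^2/|X_N|^2)$, and only
on $O(r^2)$ faces. The mean of the total difference is $O(r^4\ln N/N)$. Equation (\ref{close})
deals with $|X_N|\leq20r$, and Eq.~(\ref{edge}) with the two remaining sums. This proves
Proposition 2. \hfill$\Box$

\section{Results}\label{results}

We can now prove Eq.~(\ref{main}). Fix a small $\epsilon$ and a large integer $H$, and set
\[
 \delta=\tfrac38-\epsilon,\qquad\ell=H^\epsilon,\qquad\zeta_0=2\ell/\sqrt H .
\]
For $\zeta_0\leq\zeta\leq L$, the points $r=\zeta\sqrt N$ with $N\leq H$ fill the interval
$[\ell,2\ell]$ with spacing at most $\zeta^2/\ell$. At these points both propositions apply, and
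\be
 \Pi_\zeta(r)=r^{-5/4}U_\infty(r)+O(\ell^4\zeta^{2\delta}).              \label{match}
\ee
The space $\mathcal V_M$ is finite-dimensional and invariant under dilations. The values of one
of its elements on so dense a set therefore control its derivative on $[\ell,2\ell]$. They also
control its coefficients in the basis $(\ell/r)^i\ln^j(r/\ell)$, with constants that depend only
on $M$.

For $\zeta=\zeta_0$, both main terms in Eq.~(\ref{match}) have derivative $O(\ell^4)$. The
equation then extends to all of $[\ell,2\ell]$. Subtracting it from the equation for $\zeta$, we
find that the coefficients of $\Pi_\zeta-\Pi_{\zeta_0}$ are $O(\ell^4\zeta^{2\delta})$.

Let $u(\zeta)$ be the constant term of $\Pi_\zeta$, and put $Q=\Pi_{\zeta_0}-u(\zeta_0)$. Since
$\mathcal V_M$ contains no term with $i=1$, we get for $\ell\leq r\leq H$
\be
 |u(\zeta)-u(\zeta_0)|\leq C\ell^4\zeta^{2\delta},\qquad|Q(r)|\leq C\ell^7r^{-2},\qquad
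 |\Pi_\zeta(r)-u(\zeta)-Q(r)|\leq C\ell^7\zeta^{2\delta}r^{-2}.            \label{coef}
\ee
For $r>H$, the bound on $Q$ holds with an extra factor $(\ln r/L)^M$. We define
$u(\zeta)=u(\zeta_0)$ for $\zeta<\zeta_0$.

Now take $H/2\leq N\leq H$ in Eq.~(\ref{U}). The range $r>L\sqrt N$ is negligible. We use
Proposition 2 for $r<2\ell$, and Proposition 1 with Eq.~(\ref{coef}) for the rest. This gives
\[
 \langle n\rangle_N=\int_0^{2\ell}U_\infty(r)\frac{dr}r
 +\int_{2\ell}^{L\sqrt N}r^{1/4}\big[u(r/\sqrt N)+Q(r)\big]dr+O(\ell^7H^{-\delta}).
\]
With errors of the same order, we can extend the integral of $Q$ to infinity, and the integral
of $u$ to zero at the price of subtracting $\frac45u(\zeta_0)(2\ell)^{5/4}$. Thus
\be
 \langle n\rangle_N=A_HN^{5/8}+B_H+O(H^{-3/8+8\epsilon}),                 \label{window}
\ee
where
\[
 A_H=\int_0^L\zeta^{1/4}u(\zeta)\,d\zeta,\qquad
 B_H=\int_0^{2\ell}U_\infty(r)\frac{dr}r-\frac45u(\zeta_0)(2\ell)^{5/4}
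     +\int_{2\ell}^\infty r^{1/4}Q(r)\,dr .
\]
The same argument applies for $H/4\leq N\leq H$. We may therefore compare Eq.~(\ref{window})
for $H$ and $2H$, both at $N=H/2$ and at $N=H$. The result is
$A_{2H}-A_H=O(H^{-1+8\epsilon})$ and $B_{2H}-B_H=O(H^{-3/8+8\epsilon})$. Along the powers of 2,
$A_H$ and $B_H$ thus converge at these rates to limits $A$ and $B$. Since $\epsilon$ is
arbitrary, Eq.~(\ref{main}) follows. Finally $n\geq|X_N|$ implies
$\langle n\rangle_N\geq c\sqrt N$, which forces $A>0$. This completes the proof of the theorem.
\hfill$\Box$

The proof also identifies $B$. Taking $N=H$ in the two propositions and using
Eq.~(\ref{coef}), we get $U_\infty(r)=r^{5/4}[u(\zeta_0)+Q(r)]+O(\ell^7r^4H^{-\delta})$ for
$2\ell\leq r\leq H^{1/20}$. Inserting this in $B_H$, with $H$ of order $r^{20}$ and $\epsilon$ small,
gives
\be
 B=\lim_{r\to\infty}\left[\int_0^rU_\infty(r')\,\frac{dr'}{r'}-\frac45\,U_\infty(r)\right].  \label{B}
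\ee
The integral is twice the mean number of steps of the limiting infinite LERW in a smoothly
truncated disc, and the second term removes its $r^{5/4}$ growth. So $B$ is the sum of two
equal finite contributions, one from each end of the walk.

Let us compare with the ansatz (\ref{fit}). If $B\neq0$, the leading correction has exactly
$\Delta=5/8$ and $b_1=B/A$. If $B=0$, no correction with $\Delta<1$ exists at all. The value
$0.6$ is excluded as an asymptotic exponent in either case. Counting the $n+1$ sites instead of
the $n$ steps replaces $B$ by $B+1$. Hence $\Delta=5/8$ holds unconditionally for at least one of
these two measures of length.

We have not proved that $B\neq0$, but the published data leave little doubt. Table I of
\cite{Grassberger} gives $\langle n\rangle=39.39338$ for $N=2^8$ and $1280.5943$ for $N=2^{16}$.
If the remainder in Eq.~(\ref{main}) is ignored, these two numbers give $A\approx1.25121$ and
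$B\approx-0.65$. With this $A$, the entries for $N=2^6,2^{10},2^{12},2^{14}$ give
$\langle n\rangle-AN^{5/8}\approx-0.61,-0.66,-0.67,-0.65$. This comparison is only an
illustration, and plays no role in the proof.

\section{Conclusion}

The mean length of the planar LERW at fixed $N$ is a pure power plus a constant, up to an
error $O(N^{-3/8+\epsilon})$. This sharpens the law $D=5/4$ to a relative accuracy
$N^{-1+\epsilon}$, and it accounts for the correction measured in \cite{Grassberger}. The
exponent $\Delta=5/8$ equals $D/2$ because it comes from the ends of the walk. The bulk
correction of first order in the lattice spacing cancels when all four sides of a face are
counted. It remains open to evaluate $A$ and $B$ in closed form, and to prove the inequality
$B<0$ that the data suggest. Since Lemma 1 relies on planarity, the method says nothing about
three or four dimensions.

\end{document}
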